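\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cls}[1]{\ensuremath{\mathrm{#1}}}
\newcommand{\dlin}{\cls{DLIN}}
\newcommand{\nlin}{\cls{NLIN}}
\newcommand{\alin}{\cls{ALIN}}
\newcommand{\pplin}{\cls{PPLIN}}
\newcommand{\gaplin}{\cls{GapLIN}}
\newcommand{\linch}{\cls{LinCH}}
\newcommand{\linh}{\cls{LinH}}
\newcommand{\clin}[1]{\ensuremath{\mathrm{C}_{#1}\mathrm{LIN}}}
\newcommand{\modlin}[1]{\ensuremath{\mathrm{Mod}_{#1}\mathrm{LIN}}}
\newcommand{\dtime}{\cls{DTIME}}
\newcommand{\ntime}{\cls{NTIME}}
\newcommand{\atime}{\cls{ATIME}}
\newcommand{\pptime}{\cls{PPTIME}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\bits}{\{0,1\}}

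\title{Separating Linear-Time Counting Classes\\
and Speeding Up Nondeterminism by Alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Deterministic multitape Turing machines can be sped up by a fixed number
of quantifiers. That is how Paul, Pippenger, Szemer\'edi, and Trotter
separated deterministic from nondeterministic linear time in 1983.
However, for machines that themselves guess or count, such a speedup has
been missing, even when unboundedly many alternations are allowed.

We provide one. Nondeterministic time $t$, and even unbounded-error
probabilistic time $t$, can be simulated in time
$O(n+t(\log\log t)^{3/2}/\sqrt{\log t})$ with a fixed number of counting
quantifiers, and so also by an alternating machine. It follows that the
first two levels of the linear-time counting hierarchy differ, and that
alternating linear time strictly contains nondeterministic linear time.
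We also prove that, in linear time, counting modulo a prime differs from
nondeterminism, from every higher level of the linear-time hierarchy, and
from counting modulo any other prime. All these results are unconditional.
\end{abstract}

\section{Introduction}\label{s:intro}

Three standard ways of adding power to a time-bounded machine are
nondeterminism, counting, and alternation. Informally, a nondeterministic
machine asks whether some computation path accepts. A counting machine
asks how many do, for example whether most of them do or whether an odd
number do. An alternating machine asks who wins a game played on the
computation tree. These modes are believed to differ in power. For
polynomial time, proving any two of them different would separate
$\cls{P}$ from $\cls{PSPACE}$.

For linear time on multitape Turing machines, a little more is known.
Paul, Pippenger, Szemer\'edi, and Trotter~\cite{PPST83} proved that
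deterministic and nondeterministic linear time differ. Their argument
rests on a \emph{speedup theorem}: a fixed number of quantifiers lets one
simulate any deterministic computation in asymptotically less time. If
quantifiers could be removed at no cost, that would contradict a time
hierarchy theorem.

To repeat this argument one level higher, one has to speed up a machine
that guesses. Here there is an evident obstacle. A machine running in
time $t$ may guess $t$ bits, and a simulation running in time $o(t)$
cannot even write those bits down.

In this paper we get past that obstacle. We write the number of accepting
paths as a sum of products of sums, in which each sum is over strings of
length $o(t)$ and each product has few factors. The results are organized
as follows, with the classes defined in Section~\ref{s:prelim}.

\begin{enumerate}
\item Sections~\ref{s:networks} and~\ref{s:machines} prove this normal
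form. Section~\ref{s:quantifiers} turns it into a speedup theorem. In
particular, under a mild constructibility condition on $t$,
\[
 \ntime(t)\subseteq\pptime(t)\subseteq
 \atime\!\left(n+\frac{t\,(\log\log t)^{3/2}}{\sqrt{\log t}}\right).
\]

\item Section~\ref{s:threshold} proves $\clin1\neq\clin2$, the
linear-time analogue of $\cls{PP}\neq\cls{PP}^{\cls{PP}}$. It also proves
$\nlin\neq\alin$, and that $\pplin\not\subseteq\dtime(n\log^c n)$ for
some $c>0$.

\item Section~\ref{s:modular} proves, for all distinct primes $p$ and
$p'$, that $\modlin p$ differs from $\nlin$, from the linear-time
hierarchy, and from $\modlin{p'}$. These include the linear-time
analogues of $\cls{NP}\neq{\oplus}\cls{P}$, of
$\cls{PH}\neq{\oplus}\cls{P}$, and of
${\oplus}\cls{P}\neq\cls{Mod}_3\cls{P}$.
\end{enumerate}

\section{Related Work}\label{s:related}

Speedup theorems for multitape machines go back to the time-versus-space
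theorem of Hopcroft, Paul, and Valiant~\cite{HPV77}, whose division of a
computation into epochs and tape blocks we use. Dymond and
Tompa~\cite{DT85} simulated deterministic time $t$ in alternating time
$O(t/\log t)$. Paul et al.~\cite{PPST83} saved a factor of $\log^*t$ with
a fixed number of alternations, and Santhanam~\cite{San01} extended their
separation to time $n\sqrt{\log^* n}$. In all of these results the
machine being sped up is deterministic. Paul, Prau{\ss}, and
Reischuk~\cite{PPR80} did speed up nondeterministic machines by
alternation, but only machines with one tape.

The closest recent work is the refutation of the Exponential Time
Hypothesis by OpenAI~\cite{Ope26} and by Claude~\cite{Cla26} (see also
Mazor and Pass~\cite{MP26}). Those papers count the solutions of sparse
constraint systems on $N$ variables in time $2^{O(N/\sqrt{\log N})}$.
From that, Strassle and Subercaseaux~\cite{SS26} deduced
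$\ntime(t)\subseteq\dtime(2^{O(t/\sqrt{\log t})})$, and noted that
accepting paths can be counted within the same bound. The first step of
Section~\ref{s:machines}, which enumerates head patterns and uses one
constraint per epoch, follows their reduction.

Alternating time $s$ is contained in deterministic time $2^{O(s)}$, but
no converse is known. So those running-time bounds by themselves give
neither our speedup nor our separations, which to our knowledge were
open. We do not improve those running times, as our exponent is larger by
a factor of $(\log\log t)^{3/2}$. Our Theorem~\ref{t:network} implies
that certain sums can be evaluated in subexponential time, and that
discovery belongs to~\cite{Ope26,Cla26}. We prove the theorem from
scratch because we need its exact form.\footnote{We quote the results
of~\cite{Ope26,Cla26} as they are stated in~\cite{SS26}, and none of our
proofs depends on them. We have not compared the identity of
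Section~\ref{s:networks} with the proofs in~\cite{Ope26,Cla26,MP26}. It
may be a form of the same mechanism, and we claim no priority for that
mechanism.}

Several ingredients are classical. We expand a determinant into signed
systems of noncolliding paths, as do Lindstr\"om~\cite{Lin73} and Gessel
and Viennot~\cite{GV85}, and we factor a rotation into three
shears~\cite{Pae86}. The way we use concentration near the middle of the
Boolean cube is akin to the nonrigidity arguments of Alman and
Williams~\cite{AW17} and Dvir and Edelman~\cite{DE19}.
Lemma~\ref{l:small} is a version of Nepomnja\v{s}\v{c}i\u{\i}'s
theorem~\cite{Nep70}, and our way of reading a sign from residues is from
\cite{DL91,DMS94}. Speedups by counting quantifiers were used for
time--space tradeoffs by Allender et al.~\cite{AKRRV01} and by
Williams~\cite{Wil08}. In particular, Williams replaces a universal
quantifier by two different modular ones, as we do in
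Section~\ref{s:modular}. Those two papers speed up computations that use
little space, whereas our theorems have no space restriction.

\section{Preliminaries}\label{s:prelim}

We first define the machines and classes, then the quantifiers, and then
outline the main proof.

\subsection{Basics}

Machines are nondeterministic multitape Turing machines with two-way
infinite tapes and binary input. Each halting state carries an output in
$\{-1,0,1\}$. Let $\gap_M(x,T)$ be the sum of the outputs of the paths of
$M$ on $x$ that halt within $T$ steps. If all paths halt, let $\gap_M(x)$
be the sum over all paths (cf.~\cite{FFK94}). A machine \emph{runs in
time $t$} if, on inputs of length $n$, all its paths halt within
$O(t(n))$ steps.

The class $\pptime(t)$ consists of the sets $\{x\mid\gap_M(x)>0\}$, where
$M$ runs in time $t$. This is unbounded-error probabilistic time. It
contains $\ntime(t)$, which is the case in which no output is $-1$. We
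write $\atime(t)$ for alternating time $O(t)$~\cite{CKS81}, and $\dlin$,
$\nlin$, $\pplin$, and $\alin$ for the linear-time classes. Let $\gaplin$
be the class of functions $\gap_M$ with $M$ running in linear time. For a
prime $p$, the class $\modlin p$ consists of the sets
$\{x\mid f(x)\not\equiv0\pmod p\}$ with $f\in\gaplin$. (Counting only
accepting paths gives the same class, as an output $-1$ can be replaced
by $p-1$ accepting paths.) The linear-time hierarchy~\cite{Wra78} is
denoted by $\linh$, and its levels by $\Sigma_j\cls{LIN}$ and
$\Pi_j\cls{LIN}$.

Tuples are encoded with linear overhead, and we identify sets with
predicates. The bracket $[S]$ is 1 if $S$ is true and 0 otherwise.
Logarithms are binary, and are replaced by 1 when smaller than 1. Put
\[
 s(t)=\frac{t\,(\log\log t)^{3/2}}{\sqrt{\log t}}
 \qquad\text{and}\qquad
 \tau(n)=\frac{n\sqrt{\log n}}{(\log\log n)^{3/2}}.
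\]
Then $s(\tau(n))=\Theta(n)$ and $\tau(s(t))=\Theta(t)$. Fix a
logspace-computable integer function $K(n)\geq16$ such that
$T(n)=8^{K(n)}$ is $\Theta(\tau(n))$.\footnote{For example, let
$\lambda_1=\lceil\log n\rceil$, $\lambda_2=\lceil\log\lambda_1\rceil$,
and $\lambda_3=\lceil\log\lambda_2\rceil$, and take the larger of 16 and
$\lceil(2\lambda_1+\lambda_2-3\lambda_3)/6\rceil$.} For every machine
$M$, whether or not it always halts, define
\[
 \widetilde M(x)=\gap_M(x,T(|x|)).
\]

\subsection{Quantifiers in Linear Time}

A \emph{range} assigns to each string $z$ a set $Y_z$ of strings of
length $O(|z|)$, such that ``$y\in Y_z$'' is in $\dlin$. By the usual
constructions, $\gaplin$ contains all linear-time computable integer
functions and is closed under addition, subtraction, multiplication,
linear-time substitution of arguments, and summation over a range.

Call a class \emph{linear} if it contains $\dlin$ and is closed under
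complement, marked union, and linear-time many-one reductions. We use
three ways of forming a predicate of $z$ from a predicate $R$.
\begin{enumerate}
\item \emph{Counting}~\cite{Wag86} gives
$|\{y\in Y_z\mid R(z,y)\}|\geq\theta(z)$. Here $Y$ is a range, and the
binary integer $\theta(z)$ is linear-time computable.
\item \emph{Unique guessing} gives $(\exists y\in Y_z)\,R(z,y)$. It may
be used only if for each $z$ there is at most one such $y$.
\item \emph{Short conjunction} gives $(\forall i<k(z))\,R(z,i)$. Here
$k(z)=O(|z|)$ is linear-time computable, so $i$ has only $O(\log|z|)$
bits.
\end{enumerate}
Existential quantification and short conjunction are special cases of
counting.

Let $\clin0=\dlin$, and let $\clin{j+1}$ consist of the predicates
obtained by counting from a predicate in $\clin j$. The union of these
levels is the \emph{linear-time counting hierarchy}, $\linch$. The
following facts are standard.

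\begin{fact}\label{f:basic}
\begin{enumerate}
\item Each $\clin j$ is a linear class, and so is $\linch$.
\item $\clin1=\pplin$.
\item $\linch\subseteq\alin$.
\end{enumerate}
\end{fact}

\begin{proof}
Part~1 is an induction on $j$. For complement, count the strings $y$, up
to the length bound of the range, for which $y\notin Y_z$ or
$\neg R(z,y)$, and adjust the threshold.

For part~2, a count over a $\dlin$ predicate, minus $\theta(z)$, plus 1,
is in $\gaplin$. Conversely, encode the paths of a linear-time machine by
distinct strings of a common length $e=O(n)$. Count the strings that
encode a path with output 1, and also the strings that do not encode a
path with output $-1$. The total exceeds $2^e$ exactly if the gap is
positive.

For part~3, $\alin$ is closed under complement, and we show that it is
closed under counting. An alternating machine with random access to a bit
string can decide in logarithmic time whether at least half of the bits
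are 1~\cite{Bus87,BIS90}. Run that machine on a virtual string with two
halves of length $2^e$, where $e=O(|z|)$ and, without loss of generality,
$0\leq\theta(z)\leq2^e$. The first half lists the bits
$[y\in Y_z\wedge R(z,y)]$, padded with zeros. The second consists of
$2^e-\theta(z)$ ones followed by zeros. At each query, guess the answer
and branch universally. One branch continues, and the other checks the
answer in alternating linear time. Each path has length $O(|z|)$.
\end{proof}

\subsection{A Brief Look at the Main Proof}

We split a computation into $2^K$ epochs and place them at the vertices
of the $K$-dimensional cube. Epochs pass tape contents to each other, and
we represent the symbols they pass by tokens. A typical token has to
cross about $K/2$ edges of the cube. So cutting the cube in any one
direction severs about half of the traffic, which is far too much.

We therefore replace the real routing by a signed sum of other routings.
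In each of them, tokens move up the cube, then down, and then up, and no
two tokens ever share a slot. Nearly all slots lie within about $\sqrt K$
levels of the middle of the cube. So in every one of these routings the
average token makes only about $\sqrt K$ moves, and some directions are
rarely used. Once the few moves in those directions are fixed, the sum
splits into independent sums over small subcubes.

\section{General Upper Bounds}\label{s:upper}

All our upper bounds come from the following normal form.

\begin{theorem}\label{t:normal}
For each machine $M$ there are a constant $c$ and a function $h$, with
values in $\{-1,0,1\}$, for which the following holds. Let $K\geq16$,
$T=8^K$, $m=8^{\lceil\log K\rceil}$, and $r\geq c\,s(T)$. Then, for all
$x$,
\begin{equation}\label{e:normal}
 \gap_M(x,T)=\sum_{\alpha\in\bits^r}\ \prod_{P=1}^{m}\
 \sum_{\beta\in\bits^r}h(x,K,\alpha,P,\beta).
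\end{equation}
With read-only access to its arguments, $h$ is deterministically
computable in time polynomial in $|x|+r+T$ and, simultaneously, in work
space $O(T^{2/3}+\log(|x|+r))$.
\end{theorem}

The proof has two stages. Section~\ref{s:networks} gives such a formula
for an abstract network, and Section~\ref{s:machines} turns machines into
networks.

\subsection{A Result about Networks}\label{s:networks}

Fix $K\geq16$ and an even integer $B\geq2$. Put
\[
 V=\bits^K,\qquad g=2^K,\qquad \ell=\lceil\log K\rceil,\qquad
 q=2^\ell,\qquad \nu=g^2B.
\]
Note that $K\leq q$ and $3\ell\leq K$. The elements of $V$ are
\emph{nodes}, $\oplus$ is bitwise addition, and $\|u\|$ is the number of
ones in $u$. A \emph{word} is a string of $B$ letters from
$\{1,\dots,q\}$.

\begin{definition}
An \emph{assignment} $X$ gives a word $X_{u,u'}$ to each ordered pair of
nodes. Node $u$ sees the tuples
$\mathrm{out}_u(X)=(X_{u,u\oplus v})_{v\in V}$ and
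$\mathrm{in}_u(X)=(X_{u\oplus v,u})_{v\in V}$. A \emph{network} has, for
each node $u$, a function $\varphi_u$ from such pairs of tuples to
$\{-1,0,1\}$. Its \emph{value} is
\[
 Z=\sum_X\prod_{u\in V}\varphi_u(\mathrm{out}_u(X),\mathrm{in}_u(X)).
\]
\end{definition}

An assignment has $\nu$ letters, and so $\nu\ell$ bits.

\begin{theorem}\label{t:network}
There is an absolute constant $c_0$ such that, for every network and
every $r\geq c_0\,\nu\ell\cdot\ell^{3/2}/\sqrt K$,
\[
 Z=\sum_{\alpha\in\bits^r}\ \prod_{P=1}^{q^3}\
 \sum_{\beta\in\bits^r}h_0(\alpha,P,\beta),
\]
where $h_0$ has values in $\{-1,0,1\}$. One algorithm, given $K$ and $B$,
computes $h_0$ in time polynomial in $\nu+r$ and work space
$O(\log(\nu+r))$, apart from calls to the functions $\varphi_u$. Each bit
of the arguments of such a call is computable within the same bounds.
\end{theorem}

\subsubsection{Tokens and Gates}

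A \emph{slot} is a tuple $(u,v,j,a)$ with $u,v\in V$, $1\leq j\leq B$,
and $1\leq a\leq q$. We say that it is \emph{at} node $u$. There are
$q\nu$ slots, equally many at each node. We think of a set of slots as
the positions of some tokens.

A set $I$ of slots is \emph{proper at $u$} if for each $v$ and $j$ it
contains exactly one slot $(u,v,j,a)$. It then spells a tuple $I_u$ of
words indexed by $v$, the $j$th letter of word $v$ being that $a$. It is
\emph{proper} if it is proper at every node. Proper sets have size $\nu$,
and they correspond bijectively to assignments through
$I_u=\mathrm{out}_u(X)$. If $I$ corresponds to $X$, then
\[
 I^*=\{(u\oplus v,v,j,a)\mid(u,v,j,a)\in I\}
\]
is proper and $I^*_u=\mathrm{in}_u(X)$. Hence
\begin{equation}\label{e:proper}
 Z=\sum_{I\text{ proper}}\ \prod_{u\in V}\varphi_u(I_u,I^*_u).
\end{equation}

We now define a list of \emph{gates}. Each gate has a source slot, a
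target slot, a direction, and a coefficient. The list consists of three
phases, and each phase goes through the directions $i=1,\dots,K$ in turn.
For direction $i$ it has, in lexicographic order, one gate for each slot
$(u,v,j,a)$ with $u_i=0$ and $v_i=1$. Let $u'$ be $u$ with bit $i$ set
to~1.
\begin{itemize}
\item In phases 1 and 3, the gate has source $(u,v,j,a)$, target
$(u',v,j,a)$, and coefficient $1$.
\item In phase 2, it has source $(u',v,j,a)$, target $(u,v,j,a)$, and
coefficient $-1$.
\end{itemize}
The number of gates is $G=3Kq\nu/4$.

Given a set $I$ of occupied slots and a set $H$ of gates, go through the
list and \emph{fire} each gate of $H$, by moving a token from its source
to its target. A firing is legal if at that moment the source is occupied
and the target is empty. We call $(I,H)$ a \emph{history} if all firings
are legal and both $I$ and the final set, $J(I,H)$, are proper.

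A linear order on the slots is \emph{admissible} if the slots at each
node form an interval, ordered lexicographically by $(v,j,a)$. The nodes
may come in any order. Given such an order, the sign of a firing is the
gate's coefficient times $(-1)^e$, where $e$ is the number of slots
strictly between source and target that are occupied at that moment. Let
$\mathrm{sgn}(I,H)$ be the product of the signs of all firings.

\begin{lemma}\label{l:cancel}
The sign of a history is the same for all admissible orders. For all
proper $I$ and $J$, the signs of the histories $(I,H)$ with $J(I,H)=J$
sum to $[J=I^*]$.
\end{lemma}

\begin{proof}
We work in the exterior algebra of the rational vector space that has a
basis vector $e_\sigma$ for each slot $\sigma$. Fix an admissible order.
For a set $S$ of slots, let $e_S$ be the wedge product of its basis
vectors in increasing order.

If $S$ is proper, then $e_S$ is a product of blocks, one for each pair
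$(u,v)$, and each block has $B$ factors, ordered by $j$. Since $B$ is
even, these blocks commute. So for proper $S$ the element $e_S$ is the
same for all admissible orders.

To a gate with source $\sigma$, target $\sigma'$, and coefficient
$\epsilon$, associate the linear map that sends $e_\sigma$ to
$e_\sigma+\epsilon e_{\sigma'}$ and fixes the other basis vectors.
Consider the induced map on the exterior algebra. It fixes $e_S$ if
$\sigma\notin S$. It also fixes $e_S$ if $\sigma,\sigma'\in S$, since the
extra term then has a repeated factor. In the remaining case it sends
$e_S$ to
\[
 e_S+\epsilon(-1)^e\,e_{(S\setminus\{\sigma\})\cup\{\sigma'\}},
\]
where $e$ counts the members of $S$ strictly between $\sigma$ and
$\sigma'$. The two terms correspond to not firing and to firing. Let $A$
be the composition of the maps of all the gates, applied in list order.
Expanding shows that the sum in the lemma is the coefficient of $e_J$ in
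$Ae_I$.

The term contributed by a history $(I,H)$ is
$\mathrm{sgn}(I,H)\,e_{J(I,H)}$. It is obtained from $e_I$ by replacing,
for each fired gate in turn, the factor $e_\sigma$ by
$\epsilon e_{\sigma'}$. This operation makes no reference to the order,
and $e_I$ and $e_{J(I,H)}$ do not depend on the order. That proves the
first claim.

It remains to compute $A$. Fix $(v,j,a)$, and identify the span of the
vectors $e_{(u,v,j,a)}$, $u\in V$, with $(\mathbb Q^2)^{\otimes K}$. If
$v_i=0$, no gate of direction $i$ acts on this span. If $v_i=1$, the
gates of direction $i$ in one phase involve disjoint pairs of slots, and
together they apply a $2\times2$ matrix to the $i$th tensor factor. Maps
on different factors commute. So the three phases together apply to the
$i$th factor the matrix
\[
 \begin{pmatrix}1&0\\1&1\end{pmatrix}
 \begin{pmatrix}1&-1\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\1&1\end{pmatrix}
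 =\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Thus $Ae_{(u,v,j,a)}=(-1)^{u\cdot v}e_{(u\oplus v,v,j,a)}$. So $A$ sends
block $(u,v)$ of $e_I$ to block $(u\oplus v,v)$ of $e_{I^*}$, with the
factor $(-1)^{B(u\cdot v)}=1$. As blocks commute, $Ae_I=e_{I^*}$.
\end{proof}

Together with~\eqref{e:proper}, the lemma gives
\begin{equation}\label{e:histories}
 Z=\sum_{\text{histories }(I,H)}\mathrm{sgn}(I,H)
 \prod_{u\in V}\varphi_u(I_u,J(I,H)_u).
\end{equation}
What we have gained is that every history fires few gates.

\begin{lemma}\label{l:few}
Every history $(I,H)$ has $|H|\leq3\nu\sqrt{K\ell}$.
\end{lemma}

\begin{proof}
For a set $S$ of $\nu$ slots, let $\mu(S)$ be the average of $\|u\|-K/2$
over the slots $(u,v,j,a)\in S$. There are $q\nu/g$ slots at each node.
So for each real $\lambda$, Jensen's inequality gives
\[
 \exp(\lambda\mu(S))
 \leq\frac1\nu\cdot\frac{q\nu}{g}\sum_{u\in V}
 \exp\bigl(\lambda(\|u\|-K/2)\bigr)
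 =q\cosh^K(\lambda/2)\leq q\exp(\lambda^2K/8).
\]
Taking $\lambda=4\mu(S)/K$ yields
$\mu(S)^2\leq(K\ln q)/2\leq K\ell/2$.

Let $S_1$ and $S_2$ be the occupied sets after phases 1 and 2. A firing
in phase 1 or 3 raises $\nu\mu$ by one, and a firing in phase 2 lowers it
by one. A proper set has equally many tokens at all nodes, and so has
$\mu=0$. The three phases therefore fire exactly $\nu\mu(S_1)$,
$\nu(\mu(S_1)-\mu(S_2))$, and $-\nu\mu(S_2)$ gates. The total is at most
$4\nu\sqrt{K\ell/2}\leq3\nu\sqrt{K\ell}$.
\end{proof}

\subsubsection{Fixing the Rare Moves}

\begin{proof}[Proof of Theorem~\ref{t:network}]
For a history $(I,H)$, let $\chi(u,i)$ be the number of gates in $H$ that
have direction $i$ and source at $u$. For any such table $\chi$, let
$D(\chi)$ be the set of the $3\ell$ directions $i$ for which
$\sum_u\chi(u,i)$ is smallest, with ties broken by index. Let $F$ be the
set of gates in $H$ whose direction is in $D(\chi)$. We call $(\chi,F)$
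the \emph{summary} of the history. By Lemma~\ref{l:few},
\[
 |F|\leq\frac{3\ell}{K}\,|H|\leq\frac{9\nu\ell^{3/2}}{\sqrt K}.
\]

\emph{Encoding a summary.}
The table takes $gK\lceil\log(G+1)\rceil=O(\nu/K)$ bits. To encode $F$,
cut the gate list into consecutive groups of $q^3$ gates, the last
possibly shorter. For each group, list its members of $F$ in increasing
order, each as a 1 followed by its $3\ell$-bit position in the group, and
then write a 0. This takes
\[
 \lceil G/q^3\rceil+(3\ell+1)|F|=O(\nu\ell^{5/2}/\sqrt K)
\]
bits. Pad with zeros to length $r$. If $c_0$ is large enough, every
summary thus has a unique code $\alpha\in\bits^r$. We set $h_0=0$ unless
$\alpha$ is the code of a pair $(\chi,F)$ in which all gates of $F$ have
their direction in $D(\chi)$. Now fix such a pair, whether or not it is
the summary of a history.

\emph{Splitting into pieces.}
Fixing the coordinates in $D(\chi)$ partitions the nodes, and so the
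slots, into $2^{3\ell}=q^3$ \emph{pieces}. Number the pieces
lexicographically. We use the admissible order that sorts the nodes first
by piece and then lexicographically, so that each piece is an interval of
slots. A gate whose direction is not in $D(\chi)$ has both ends in one
piece, and we call it \emph{internal} to that piece.

For a piece $P$, the string $\beta$ gives, as bit vectors padded with
zeros, a set $I^P$ of slots of $P$ and a set $H^P$ of gates internal to
$P$. This needs at most $(q\nu+G)/q^3\leq\nu/K$ bits. If $\beta$ does not
have this form, $h_0$ is 0.

Otherwise, start from $I^P$ and go through the gates of $H^P\cup F$ in
list order, keeping track only of the slots of $P$. At each such gate do
the following.
\begin{enumerate}
\item Record the factor $(-1)^e$, where $e$ is the number of occupied
slots \emph{of $P$} strictly between the source and the target.
\item If the source is in $P$, require it to be occupied, empty it, and
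record the gate's coefficient as a factor.
\item If the target is in $P$, require it to be empty, and occupy it.
\end{enumerate}
Let $J^P$ be the final set. Require $I^P$ and $J^P$ to be proper at every
node of $P$. Also require, for each node $u$ of $P$ and each $i$, that
exactly $\chi(u,i)$ gates of $H^P\cup F$ have direction $i$ and source at
$u$. If some requirement fails, $h_0(\alpha,P,\beta)=0$. Otherwise,
$h_0(\alpha,P,\beta)$ is the product of the recorded factors and of
$\varphi_u(I^P_u,J^P_u)$ over the nodes $u$ of $P$.

\emph{Correctness.}
Choose one pair $(I^P,H^P)$ for each piece, and put $I=\bigcup_PI^P$ and
$H=F\cup\bigcup_PH^P$. The only gates of $H$ that touch a slot of $P$ are
in $H^P\cup F$. So all requirements hold in all pieces exactly if $(I,H)$
is a history with summary $(\chi,F)$, and each such history arises from
exactly one choice.

In that case the recorded factors multiply to $\mathrm{sgn}(I,H)$. For an
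internal gate, all slots between its ends lie in its own piece. For a
gate in $F$, each piece accounts for its own occupied slots between the
ends, and exactly one piece records the coefficient. Therefore
$\prod_P\sum_\beta h_0(\alpha,P,\beta)$ is the sum of those terms
of~\eqref{e:histories} whose summary is $(\chi,F)$. Summing over $\alpha$
gives $Z$.

\emph{Resources.}
Slots, gates, and counts have $O(\log\nu)$ bits. The formats of $\alpha$
and $\beta$, the set $D(\chi)$, and membership in $H^P\cup F$ can be
determined by scanning with a fixed number of counters. The occupied set
is never stored. The occupancy of a slot at a given moment is its initial
bit, plus the number of earlier firings into it, minus the number of
earlier firings out of it. We recompute this whenever it is needed. That
gives every test, every sign, and every bit of $I^P_u$ and $J^P_u$ within
the stated bounds.
\end{proof}

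\subsection{Applying the Result about Networks to Turing Machines}
\label{s:machines}

\begin{proof}[Proof of Theorem~\ref{t:normal}]
Let $g=2^K$, so that $T=g^3$. Give each halted configuration a single
transition, which changes nothing. Then $\gap_M(x,T)$ is the sum of the
outputs of all paths of exactly $T$ steps, where a path that has not
halted has output 0.

\emph{Epochs and messages.}
Divide time into $g$ \emph{epochs} of $g^2$ steps, and each tape into
\emph{blocks} of $g^2$ cells. A \emph{pattern} $\pi$ names, for each
epoch and tape, the block in which the head starts that epoch. It has
$O(g\log g)$ bits. The \emph{window} of an epoch consists of these blocks
and their two neighbors on each tape. No head leaves the window during
the epoch.

Fix $\pi$. Each epoch sends the following messages.
\begin{enumerate}
\item To itself, it sends its sequence of $g^2$ transitions.
\item To the next epoch, if there is one, it sends its final state and
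head positions.
\item For each block of its window that is in some later window, it sends
the final contents of the block to the first later epoch whose window
contains that block.
\end{enumerate}
The pattern determines who sends what to whom. Each epoch sends at most
$\kappa$ messages and receives at most $\kappa$, where $\kappa$ depends
only on $M$. Each message has $O(g^2)$ bits. With $\ell$ and $q$ as in
Section~\ref{s:networks}, we fix a one-to-one encoding of messages by
strings of exactly $gw$ letters from $\{1,\dots,q\}$, where
$w=O(g/\ell)$.

Given arbitrary strings as its sent and received messages, an epoch makes
these checks. All strings must be valid encodings. The heads must start
in the blocks named by $\pi$. The transitions must be legal, starting
from the received state, head positions, and block contents. (The first
epoch uses the initial state and head positions, and a block that is not
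received has its initial contents, which are determined by $x$.) Finally,
the other sent messages must describe the result. The \emph{weight} of
the epoch is 1 if all checks succeed and 0 otherwise, except that the
weight of the last epoch is also multiplied by the output.

By induction on the epochs, the choices of messages that pass all checks
correspond bijectively to the $T$-step paths with pattern $\pi$. Let
$Z_\pi$ be the sum, over all choices of messages, of the product of the
weights. Then $\gap_M(x,T)=\sum_\pi Z_\pi$.

\emph{Spreading the messages.}
Identify the epochs with the nodes in $V$. Cut each message into $g$
fragments of $w$ letters, indexed by $V$. Fragment $u$ of every message
will be relayed by node $u$. Let $B=2\kappa w$, and view a word
$X_{u,u'}$ as $2\kappa$ fields of $w$ letters. Its first $\kappa$ fields
hold fragment $u'$ of each message that $u$ sends. Its last $\kappa$
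fields hold fragment $u$ of each message that $u'$ receives.

From the words it sees, node $u$ can assemble all messages that it sends
or receives. Also, for each message from any node $u_1$ to any node
$u_2$, it sees both copies of fragment $u$, one in $X_{u_1,u}$ and one in
$X_{u,u_2}$. Let $\varphi_u$ be the weight of epoch $u$ if all these
pairs of copies agree and all unused fields of the words $X_{u,u'}$
contain only the letter 1. Let it be 0 otherwise. This network has value
$Z_\pi$, and it has $\nu\ell=g^2B\ell=O(T)$.

Apply Theorem~\ref{t:network} to each of these networks, and make $\pi$ a
fixed-length prefix of $\alpha$. (Ill-formed strings get value 0, and
surplus bits of $\beta$ must be zero.) The length needed is
$O(g\log g+T\ell^{3/2}/\sqrt K)=O(s(T))$, and the number of pieces is
$q^3=m$. Given access to $x$, $\pi$, and its arguments, each $\varphi_u$
can be evaluated in polynomial time, storing $O(g^2)=O(T^{2/3})$ bits and
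a fixed number of pointers.
\end{proof}

\subsection{From the Normal Form to Quantifiers}\label{s:quantifiers}

The function $h$ takes polynomial rather than linear time. However, it
uses little space, and that is enough.

\begin{lemma}\label{l:small}
Let $\calc$ be a linear class closed under unique guessing and short
conjunction, and let $R\in\calc$. Suppose $L$ is decided by a
deterministic machine with read-only input $z$ that uses polynomial time
and work space $O(|z|^{3/4})$, and that may ask whether $R(z,y)$ holds
for a string $y$ on its work tape. Then $L\in\calc$.
\end{lemma}

\begin{proof}
Let $b\geq2$ be the least power of two with $b^4\geq|z|$. Encode
configurations, without $z$ but with the position of the input head, by
strings of a common length $O(b^3)$. We may assume that there is one
accepting configuration. Let halting configurations, and strings that
encode no configuration, be their own successors. Let $S_j(z,C,C')$ say
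that $C$ and $C'$ have the common length and that $C'$ is reached from
$C$ in exactly $b^j$ steps.

A step that is not a query can be checked in linear time, and checking a
query step reduces to $R$ or to its complement. So $S_0\in\calc$. Next,
$S_{j+1}(z,C,C')$ holds exactly if there is a sequence
$C=C_0,C_1,\dots,C_b=C'$ such that $S_j(z,C_i,C_{i+1})$ for all $i<b$.
The sequence has $O(b^4)=O(|z|)$ bits, and by determinism there is at
most one. So each $S_j$ is in $\calc$. For a large enough constant $j$,
the set $L$ reduces to $S_j$ in linear time.
\end{proof}

For a prime $p$, let $\calf_p$ be the class of functions $f\bmod p$ with
$f\in\gaplin$. It inherits the closure properties of $\gaplin$. By
Fermat's little theorem, $[f=a]=1-(f-a)^{p-1}$ in $\mathbb F_p$. So a
function into $\mathbb F_p$ is in $\calf_p$ exactly if each of its level
sets is in $\modlin p$. In particular, a set is in $\modlin p$ exactly if
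its characteristic function is in $\calf_p$. It follows that $\modlin p$
is a linear class that is closed under unique guessing.

\begin{theorem}\label{t:truncated}
Let $M$ be any machine.
\begin{enumerate}
\item\label{p:sign} $\{x\mid\widetilde M(x)>0\}\in\linch$.
\item\label{p:mod} If $p$ is prime and $\modlin p$ is closed under short
conjunction, then $\widetilde M\bmod p$ is in $\calf_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n=|x|$, and use Theorem~\ref{t:normal} with $K=K(n)$. As
$s(T(n))=O(n)$, we can take $r$ to be a constant multiple of $n+1$. We
have $m=O(\log^3n)$, and $h$ is computable in polynomial time and space
$O(n^{3/4})$. Write
\[
 f(x,\alpha,P)=\sum_{\beta\in\bits^r}h(x,K,\alpha,P,\beta),
 \qquad\text{so that}\qquad
 \widetilde M(x)=\sum_{\alpha\in\bits^r}\prod_{P=1}^m f(x,\alpha,P).
\]

We begin with part~\ref{p:mod}. By Lemma~\ref{l:small}, the level sets of
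$h$ are in $\modlin p$. So $h\bmod p$ is in $\calf_p$, and hence so is
$f\bmod p$. In $\mathbb F_p$ we have
\[
 \prod_{P=1}^m f(x,\alpha,P)=
 \sum_{(a_1,\dots,a_m)\in\mathbb F_p^m}a_1\cdots a_m\cdot
 \bigl[(\forall P)\ f(x,\alpha,P)=a_P\bigr].
\]
The bracket is a short conjunction of level sets, and so by assumption it
is in $\calf_p$. The remaining operations, including the sum over
$\alpha$, preserve $\calf_p$.

For part~\ref{p:sign}, the value $\widetilde M(x)$ may have too many bits
to be guessed in linear time. So we work with its residues modulo primes
$p$ that are at most a fixed polynomial in $n$. The prime is now an
additional argument. Call a function \emph{definable} if its graph is in
$\linch$. Lemma~\ref{l:small} applies to $\linch$, and a machine as in
that lemma can evaluate a definable residue by trying all its possible
values.

Suppose that $a(z,y)\in\{0,\dots,p-1\}$ is definable, where $p$ is part
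of $z$. We claim that $\bigl(\sum_{y\in Y_z}a(z,y)\bigr)\bmod p$ is
definable. The integer sum is the number of pairs $(y,j)$ with $y\in Y_z$
and $0\leq j<a(z,y)$, and that condition is in $\linch$. The sum has
$O(|z|)$ bits. So we can guess its value $e$, check that the count is at
least $e$ and not at least $e+1$, and reduce $e$ modulo $p$ in small
space. This proves the claim.

Now $h\bmod p$ is definable by Lemma~\ref{l:small}, and $f\bmod p$ is
definable by the claim. The residue of $\prod_Pf(x,\alpha,P)$ is
definable by Lemma~\ref{l:small}, multiplying the factors one at a time.
By the claim again, $\widetilde M(x)\bmod p$ is definable. By one more
use of Lemma~\ref{l:small}, it suffices to decide whether
$\widetilde M(x)>0$ in polynomial time and logarithmic space, given these
residues.

Let $W=2\widetilde M(x)-1$. This is a nonzero integer, it is positive
exactly if $\widetilde M(x)>0$, and $|W|\leq2^{O(T(n))}$. Let $Q$ be the
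product of the first $k$ primes $p_1,\dots,p_k$, where $k$ is a constant
multiple of $T(n)$ large enough that $|W|\leq Q/8$. These primes are
polynomially bounded. For $e\geq0$, put $\rho_e=2^eW/Q$. By the Chinese
remainder theorem,
\[
 \rho_e\equiv\sum_{j=1}^k
 \frac{\bigl(2^eW\,(Q/p_j)^{-1}\bigr)\bmod p_j}{p_j}\pmod 1,
\]
where the inverse is taken modulo $p_j$. Each numerator can be computed
in logarithmic space from $W\bmod p_j$. Adding the fractions with
$O(\log n)$ bits of precision gives a number $\hat\rho_e\in[-1/2,1/2)$
that is within $1/32$ of $\rho_e$ modulo 1. Try $e=0,1,2,\dots$, stop as
soon as $|\hat\rho_e|\geq1/8$, and report the sign of $\hat\rho_e$.

We have $|\rho_0|\leq5/16$. Whenever $|\rho_e|\leq5/16$, there is no
wraparound, and so $|\hat\rho_e-\rho_e|\leq1/32$. If we then stop, the
reported sign is that of $W$. If we do not stop, then $|\rho_e|<5/32$,
and so $|\rho_{e+1}|\leq5/16$. Since $|W|\geq1$, we stop with
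$e\leq\log Q$, which is polynomial in $n$.
\end{proof}

We can now state the speedup theorem.

\begin{theorem}\label{t:speedup}
\begin{enumerate}
\item $\pptime(\tau)\subseteq\linch$.
\item Let $t(n)\geq n$. Suppose that on inputs of length $n$ one can
deterministically write a string of some length
$s'(n)=\Theta(n+s(t(n)))$ in time $O(s'(n))$. Then each set in
$\pptime(t)$ reduces in time $O(s'(n))$ to a set in $\linch$.
Consequently,
\[
 \ntime(t)\subseteq\pptime(t)\subseteq\atime(n+s(t)).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ run in time $t$. Let $M'$, on input $x10^j$, erase the suffix
$10^j$ and run $M$ on $x$. Its paths have length $O(N+t(n))$, where
$n=|x|$ and $N=n+1+j$. Take $j=c\,s'(n)+c$. Since $T(N)=\Theta(\tau(N))$,
$\tau(N)=\omega(N)$, and $\tau(s(t))=\Theta(t)$, all paths halt within
$T(N)$ steps if the constant $c$ is large enough. Then
$\gap_M(x)=\widetilde{M'}(x10^j)$. Part~2 follows from
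Theorem~\ref{t:truncated} and Fact~\ref{f:basic}. For $t=\tau$ the
reduction runs in linear time, which gives part~1.
\end{proof}

\section{Separations for Specific Classes}\label{s:separations}

We now combine the upper bounds with diagonalization. One machine serves
for all our separations. It uses the tape reduction of Book, Greibach,
and Wegbreit~\cite{BGW70}, which preserves the number of paths with each
nonzero output.

\begin{lemma}\label{l:diagonal}
There is a machine $U$ such that, for each machine $M$ running in time
$o(\tau(n))$, there is a string $z$ with $\widetilde U(z)=\gap_M(z)$.
\end{lemma}

\begin{proof}
On input $z$, the machine $U$ reads a self-delimiting code of a machine
$M$ from the start of $z$, and outputs 0 if there is none. It then
guesses a string, with one path for each string. It checks that this is
the unique encoding of a sequence of transitions of $M$ in which the
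first state is initial, consecutive states agree, and the last state is
halting. Each transition includes the symbols read, the symbols written,
and the head moves. For each tape of $M$ in turn, $U$ replays the
sequence on that tape, starting from its initial contents on input $z$,
and checks the symbols read. If all checks succeed, $U$ gives the output
of the last state. Otherwise it outputs 0.

A fixed number of tapes suffices for this. The successful guesses
correspond bijectively to the halting paths of $M$ on $z$, and a path of
length $e$ is guessed and checked in at most $c_M(e+|z|)$ steps, for a
constant $c_M$. If $M$ runs in time $o(\tau(n))$ and $z$ is the code of
$M$ followed by enough zeros, all successful guesses thus finish within
$T(|z|)$ steps. All other paths contribute 0.
\end{proof}

\subsection{Threshold Counting and Alternation}\label{s:threshold}

\begin{theorem}\label{t:threshold}
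\begin{enumerate}
\item There is a set in $\linch$, and so in $\alin$, that is not in
$\pptime(t)$ for any $t=o(\tau)$. In particular, $\nlin\subsetneq\alin$
and $\pplin\subsetneq\alin$.
\item $\clin1\subsetneq\clin2$.
\item There is a constant $c>0$ such that
$\pplin\not\subseteq\dtime(n\log^cn)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L=\{z\mid\widetilde U(z)\leq0\}$. By Theorem~\ref{t:truncated} and
closure under complement, $L\in\clin d$ for some $d\geq1$. If
$L=\{z\mid\gap_M(z)>0\}$ with $M$ running in time $o(\tau)$, then the
string given by Lemma~\ref{l:diagonal} is in $L$ exactly if it is not.
This proves part~1.

If $\clin2=\clin1$, then by induction every level above the first equals
$\clin1=\pplin$. So $L\in\pplin$, which contradicts part~1.

For part~3, let $c=1/(3d)$, and suppose that
$\pplin\subseteq\dtime(n\log^cn)$. We show by induction that
$\clin j\subseteq\dtime(n\log^{jc}n)$. This is clear for $j=0$. Let a set
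be obtained by counting from a predicate $R\in\dtime(n\log^{jc}n)$. Pad
its input to length $\Theta(n\log^{jc}n)$, and evaluate $R$ using the
padding as a clock. The padded problem is in $\clin1=\pplin$, and so the
original one is in $\dtime(n\log^{(j+1)c}n)$. Taking $j=d$ puts $L$ in
$\dtime(n\log^{1/3}n)$, which again contradicts part~1.
\end{proof}

\subsection{Modular Counting}\label{s:modular}

In polynomial time, counting modulo a prime is closed under conjunctions
of polynomially many instances, simply by multiplying. In linear time the
corresponding closure fails, and this one failure yields all our modular
separations.

\begin{theorem}\label{t:modular}
Let $p$ be a prime.
\begin{enumerate}
\item $\modlin p$ is not closed under short conjunction.
\item $\modlin p$ differs from $\linh$, and from $\Sigma_j\cls{LIN}$ and
$\Pi_j\cls{LIN}$ for each $j\geq1$. In particular,
$\modlin p\neq\nlin$.
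\item $\modlin p\neq\modlin{p'}$ for each prime $p'\neq p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\modlin p$ is closed under short conjunction. By
Theorem~\ref{t:truncated}, $\widetilde U\bmod p$ is in $\calf_p$. So some
linear-time machine $M$ has $\gap_M(z)\equiv\widetilde U(z)+1\pmod p$ for
all $z$. This contradicts Lemma~\ref{l:diagonal}, and proves part~1.

The classes $\linh$ and $\Pi_j\cls{LIN}$, $j\geq1$, are closed under
short conjunction, and so they differ from $\modlin p$. Since $\modlin p$
is closed under complement, it also differs from $\Sigma_j\cls{LIN}$.

For part~3, suppose that $\modlin p=\modlin{p'}$, and call this class
$\calc$. We show that $\calc$ is closed under short conjunction, which
contradicts part~1. Let $R\in\calc$, and let $k=k(z)$ be the length of
the conjunction. For $a\in\mathbb F_p^k$, which has $O(|z|)$ bits, let
$S(z,a)$ be the predicate
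\[
 \sum_{i<k}a_i\cdot[\neg R(z,i)]\equiv1\pmod p.
\]
It is a level set of a function in $\calf_p$, and so it is in $\calc$.
Its characteristic function is therefore in $\calf_{p'}$, and so is the
number, modulo $p'$, of vectors $a$ that satisfy $S(z,a)$. If $R(z,i)$
holds for all $i<k$, there is no such vector. Otherwise there are exactly
$p^{k-1}$, which is not a multiple of $p'$. So the conjunction is a level
set of a function in $\calf_{p'}$, and thus is in $\calc$.
\end{proof}

\section{Conclusions}

We have shown that a fixed number of counting quantifiers speeds up every
nondeterministic or counting multitape machine, and we have used this to
separate linear-time classes that lie above deterministic linear time.
Table~\ref{tab:compare} sets the speedup beside the classical ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
Simulated machine & Simulating machine & Factor saved & Reference\\
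\midrule
deterministic & alternating & $\log t$ & \cite{DT85}\\
deterministic & $O(1)$ alternations & $\log^*t$ & \cite{PPST83}\\
nondeterministic or counting & alternating & $(\log t)^{1/2-o(1)}$
 & Thm.~\ref{t:speedup}\\
nondeterministic or counting & $O(1)$ counting quantifiers
 & $(\log t)^{1/2-o(1)}$ & Thm.~\ref{t:speedup}\\
\end{tabular}
\caption{\label{tab:compare}Speedups of time-$t$ multitape Turing
machines}
\end{table}

Several questions remain. Our sums rely on exact cancellation, and we do
not know how to replace them by a fixed number of existential and
universal quantifiers. Doing so would prove $\nlin\neq\cls{coNLIN}$. We
also do not separate $\nlin$ from $\pplin$, or $\clin2$ from $\clin3$.
Parts~2 and~3 of Theorem~\ref{t:modular} show that classes are unequal
without saying which inclusion fails, and it would be good to know, for
example, that $\modlin2\not\subseteq\nlin$. Finally,
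Section~\ref{s:machines} uses the locality of tapes, and we leave open
whether the separations hold for random-access machines.

\end{document}
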